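\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Hs}{\mathsf{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\tr}{tr}

\title{Strict convexity of the surface tension\\ and optimal fluctuations for random hives}
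\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the surface tension of Knutson--Tao hives is locally uniformly convex and has a locally Lipschitz gradient. We also show that, for every nondegenerate mean Hessian, the covariance of a uniformly random periodic hive is comparable to that of the Gaussian membrane model. In particular, a random hive of period~$n$ differs from a quadratic polynomial by a quantity of exact order~$n$. The proof rests on a coarse-grained ellipticity estimate for the Helffer--Sj\"ostrand operator of the hive polytope, whose coefficients take only the values zero and infinity.
\end{abstract}

\section{Introduction}

\subsection{Statement of results}

We study random functions on the triangular lattice which are concave on each rhombus. Identify the lattice with~$\Z^2$, with edges in the directions~$a_1=(1,0)$, $a_2=(0,1)$ and~$a_3=(-1,-1)$. For~$\{i,j,k\}=\{1,2,3\}$, the \emph{rhombus}~$\rho=(x,i)$ \emph{based at}~$x$ has obtuse vertices~$x$ and~$x-a_i$, and acute vertices~$x+a_j$ and~$x+a_k$. A function~$h$ is a \emph{hive} if, for every rhombus,
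\begin{equation}
\label{e.hive}
(\Hs h)_\rho \coloneqq h(x)+h(x+a_j+a_k)-h(x+a_j)-h(x+a_k)\geq 0\,.
\end{equation}
Hives were introduced by Knutson and Tao~\cite{KT99}. On a triangle with prescribed boundary values, the number of integer hives is a Littlewood--Richardson coefficient. The volume of the set of real hives gives, up to Vandermonde factors, the law of the spectrum of a sum of two independent, unitarily invariant Hermitian matrices with given spectra~\cite{KT01}.

Let~$\ell_1(x)=x_2$, $\ell_2(x)=-x_1$ and~$\ell_3(x)=x_1-x_2$. For~$s\in\R^3$, the polynomial~$q_s\coloneqq-\frac12\sum_i s_i\ell_i^2$ satisfies~$(\Hs q_s)_{(x,i)}=s_i$. A \emph{periodic hive} with mean Hessian~$s\in(0,\infty)^3$ is a hive of the form~$q_s+g$, where~$g$ is a mean-zero function on the torus~$\T=(\Z/n\Z)^2$. Writing~$\cR=\T\times\{1,2,3\}$, these functions~$g$ form the polytope
\begin{equation*}
P_n(s)\coloneqq\Bigl\{g\in\R^{\T}: \sum_x g(x)=0\,,\quad \eta_\rho\coloneqq s_i+(\Hs g)_\rho\geq0 \ \text{ for all }\rho=(x,i)\in\cR\Bigr\}\,.
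\end{equation*}
We denote its uniform probability measure by~$\P$. The \emph{surface tension} is
\begin{equation}
\label{e.sigma}
\sigma(s)\coloneqq\lim_{n\to\infty}\sigma_n(s)\,,\qquad \sigma_n(s)\coloneqq-n^{-2}\log \mathrm{vol}_{n^2-1}P_n(s)\,.
\end{equation}
The limit exists and is finite by~\cite{Nar20}. Each~$\sigma_n$ is convex by the Brunn--Minkowski inequality, so the convergence is locally uniform. Our first result is that this convexity is strict.

\begin{theorem}
\label{t.sigma}
For every compact convex set~$S\subset(0,\infty)^3$ there exists~$C=C(S)<\infty$ such that
\begin{equation*}
s\mapsto\sigma(s)-\frac{1}{2C}|s|^2\qquad\text{and}\qquad s\mapsto\frac C2|s|^2-\sigma(s)
\end{equation*}
are convex on~$S$. In particular, $\sigma$ is strictly convex and belongs to~$C^{1,1}_{\mathrm{loc}}((0,\infty)^3)$.
\end{theorem}

Our second result determines the size of the fluctuations. Let~$V\coloneqq\Hs(\R^\T)\subset\R^{\cR}$, with the Euclidean norm of~$\R^\cR$.

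\begin{theorem}
\label{t.var}
For every compact set~$S\subset(0,\infty)^3$ there exist~$C$ and~$n_0$ such that the following holds for all~$s\in S$ and~$n\geq n_0$. For every Lipschitz function~$F:\R^\cR\to\R$,
\begin{equation}
\label{e.var.Lip}
\Var[F(\eta)]\leq C\sum_{\rho\in\cR}\|\partial_\rho F\|_{L^\infty}^2\,,
\end{equation}
and for every~$f\in V$,
\begin{equation}
\label{e.var.two}
C^{-1}|f|^2\leq\Var[f\cdot\eta]\leq C|f|^2\,.
\end{equation}
\end{theorem}

Every linear functional of~$g$ equals~$f\cdot\Hs g$ for a unique~$f\in V$. Its variance under the Gaussian density proportional to~$\exp(-\frac12|\Hs g|^2)$ is~$|f|^2$. Thus~\eqref{e.var.two} compares the covariance of a random hive, from both sides and at all wavelengths, with that of a Gaussian membrane model. This has the following consequence.

\begin{corollary}
\label{c.sup}
In the setting of Theorem~\ref{t.var}, for every~$x\in\T$ and~$\lambda>0$,
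\begin{equation*}
C^{-1}n^2\leq\Var[g(x)]\leq Cn^2\qquad\text{and}\qquad \P\Bigl[\max_{\T}|g|\geq\lambda n\Bigr]\leq Ce^{-\lambda/C}\,.
\end{equation*}
\end{corollary}

Theorem~\ref{t.sigma} also bears on the variational problem for hives with boundary values. Let~$T=\{x\in\R^2:0\leq x_2\leq x_1\leq1\}$. A \emph{continuum hive} is a function~$h\in C(T)$ such that the three distributions~$\mathsf D_ih\coloneqq\partial_{a_j}\partial_{a_k}h$ are nonnegative measures in the interior of~$T$. With~$(\mathsf Dh)_{\mathrm{ac}}$ the density of the absolutely continuous part, set
\begin{equation*}
J(h)\coloneqq\int_T\sigma\bigl((\mathsf Dh)_{\mathrm{ac}}\bigr)\,.
\end{equation*}
Here~$\sigma=+\infty$ outside~$(0,\infty)^3$, and~$J(h)=+\infty$ if the positive part of the integrand is not integrable.

\begin{corollary}
\label{c.unique}
Suppose that~$h_1$ and~$h_2$ minimize~$J$ among continuum hives with given boundary values, and that the minimum is finite. Then~$(\mathsf Dh_1)_{\mathrm{ac}}=(\mathsf Dh_2)_{\mathrm{ac}}$ almost everywhere. If~$\mathsf Dh_1$ has no singular part, then~$h_1=h_2$.
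\end{corollary}

The periodic model is due to Narayanan~\cite{Nar20}. He showed that the~$\ell^\infty$ diameter of~$P_n(s)$ is at least of order~$n^2$. He then proved that~$\max|g|\leq n^{7/4+\eps}$ with high probability, under a condition on~$s$ which holds, for example, when~$s_1=s_2\leq s_3$. Corollary~\ref{c.sup} removes the condition and gives the optimal exponent. Narayanan and Sheffield~\cite{NS24} proved large deviation principles for hives and for the spectrum of a sum of random matrices, with rate functions built from~$J$. Bounds on~$\sigma$ were obtained by Gangopadhyay and Narayanan~\cite{GN24}. For hives with GUE boundary values, Narayanan, Sheffield and Tao~\cite{NST24} proved that the variance is~$o(n^4)$, and Narayanan~\cite{Nar25} proved convergence to a limit shape. These last two papers use the octahedron recurrence and the GUE minor process. To our knowledge, the strict convexity and the differentiability of~$\sigma$ have remained open. We do not prove uniqueness in Corollary~\ref{c.unique} when all minimizers have singular parts, and we do not identify a scaling limit for~$g$.

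Much more is known when the energy depends on first differences. Sheffield~\cite{She05} proved strict convexity of the surface tension for convex nearest-neighbour potentials by cluster swapping. Fluctuation bounds without uniform convexity were proved by Magazinov and Peled~\cite{MaP22}, Dario~\cite{Dar23} and Sellke~\cite{Sel24}, and the preprint~\cite{OAI26} obtains the scaling limit of uniform Lipschitz functions on the triangular lattice. The constraint~\eqref{e.hive} involves four points. It is not preserved by maxima and minima, or by a change of sign, so the monotonicity and symmetry arguments which are common in that literature are not available.

A related viewpoint appears in the paper of Lau~\cite{Lau25}, which proves homogenization for elliptic equations whose coefficients have no pointwise bounds. Its key idea, which builds on Armstrong and Kuusi~\cite{AK25}, is to require ellipticity only after coarse-graining. One bounds \emph{averages} of a gradient by the energy, and controls the coefficients in a norm of negative regularity, given by a discounted sum over scales. We borrow this language for an analogous estimate in configuration space, although we do not invoke any theorem of~\cite{Lau25}.

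By the Helffer--Sj\"ostrand representation~\cite{HS94,NaSp97}, covariances for a Hamiltonian~$\sum_\rho U(\eta_\rho)$ are governed by the following energy of a vector field~$\beta=\beta(\eta)\in V$:
\begin{equation*}
\sum_{\rho\in\cR}\E\bigl[|D\beta_\rho|^2+U''(\eta_\rho)\beta_\rho^2\bigr]\,.
\end{equation*}
For hives the coefficient~$U''(\eta_\rho)$ vanishes almost surely. It survives only as the boundary condition~$\beta_\rho=0$ on~$\{\eta_\rho=0\}$. We nevertheless prove the coarse-graining inequality
\begin{equation}
\label{e.cg.intro}
\bigl(\E|\beta_\rho|\bigr)^2\leq C\,\E|D\beta_\rho|^2\,,
\end{equation}
with~$C$ independent of~$n$. We first show that the energy is elliptic on a likely event in a finite box, with a constant which deteriorates rapidly as the box grows. We then bound a cutoff of this event in~$H^{-1}(\P)$ by summing over scales. The scales are the times of Eldan's stochastic localization~\cite{Eld13}, which was used to estimate~$H^{-1}$ norms by Klartag and Lehec~\cite{KL22}. For the bounds in the opposite direction we move clusters of nearly saturated constraints rigidly, an idea of Richthammer~\cite{Ric07} and of Mi\l o\'s and Peled~\cite{MiP15}.

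Section~\ref{ss.notation} fixes notation and deduces the two corollaries. Section~\ref{s.box} contains the estimates in a box, and Section~\ref{s.scales} proves~\eqref{e.cg.intro}. The two theorems are proved in Section~\ref{s.proofs}. The general facts that we need about log-concave measures are collected in Appendix~\ref{s.app}.

\subsection{Notation and proofs of the corollaries}
\label{ss.notation}

We fix a compact convex set~$S\subset(0,\infty)^3$, and always assume that~$s\in S$ and that~$n$ is large depending on~$S$. Constants~$C,c>0$ depend only on~$S$ and may change from line to line. We write~$Q_r=\{x\in\Z^2:|x|_\infty\leq r\}$, and use the same symbol for its image in~$\T$.

For~$\kappa\in(-\pi,\pi]^2$ let~$d_i=2|\sin(\kappa\cdot a_i/2)|$. Since~$a_1+a_2+a_3=0$ we have~$d_i\leq d_j+d_k$, so the two largest of these numbers are comparable to~$|\kappa|$. The symbol of~$\Hs^*\Hs$ therefore satisfies
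\begin{equation}
\label{e.symbol}
c|\kappa|^4\leq d_1^2d_2^2+d_2^2d_3^2+d_3^2d_1^2\leq C|\kappa|^4\,.
\end{equation}
In particular the kernel of~$\Hs$ on~$\R^\T$ consists of the constants. We regard~$s\in\R^3$ as the element~$(x,i)\mapsto s_i$ of~$\R^\cR$, which is orthogonal to~$V$. Then~$\eta=s+\Hs g$ is uniformly distributed on
\begin{equation*}
K_s\coloneqq(s+V)\cap[0,\infty)^\cR\,.
\end{equation*}
On~$K_s$ we have~$\sum_x\eta_{(x,i)}=n^2s_i$. Hence~$|\eta|\leq Cn^2$, and~$\E[\eta_{(x,i)}]=s_i$ by translation invariance.

For a polytope~$K\subset\R^\cR$ we let~$D$ denote the Euclidean gradient along its affine hull. For a vector field~$\beta$ we write~$\|D\beta\|^2=\sum_\rho|D\beta_\rho|^2$. The space~$H^1_\rho(K)$ consists of the functions in~$H^1(K)$ whose trace vanishes almost everywhere on~$\partial K\cap\{\eta_\rho=0\}$.

\begin{proof}[Proof of Corollary~\ref{c.sup}]
We have~$\E[g(x)]=0$ by translation invariance. By~\eqref{e.var.two} and~\eqref{e.symbol}, the variance of~$g(x)$ is comparable to~$n^{-2}\sum_\kappa|\kappa|^{-4}$, where the sum runs over the nonzero~$\kappa\in\frac{2\pi}n\Z^2\cap(-\pi,\pi]^2$. This is of order~$n^2$. Similarly,
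\begin{equation*}
\Var[g(x)-g(y)]\leq Cn^{-2}\sum_\kappa\frac{|\kappa|\,|x-y|}{|\kappa|^4}\leq Cn|x-y|\,,
\end{equation*}
so that~$\|g(x)-g(y)\|_{L^8(\P)}\leq C(n|x-y|)^{1/2}$ by~\eqref{e.Borell}. Join each~$x\in\{0,\dots,n-1\}^2$ to the origin by rounding its coordinates down to multiples of~$3,3^2,\dots$ in turn. At scale~$3^m\leq n$ these chains use at most~$C(n3^{-m})^2$ different increments, each of length at most~$C3^m$. Thus
\begin{equation*}
\E\Bigl[\max_\T|g|\Bigr]\leq Cn+C\sum_{1\leq 3^m\leq n}(n3^{-m})^{1/4}(n3^m)^{1/2}\leq Cn\,.
\end{equation*}
Applying~\eqref{e.Borell} to the norm~$\max|g|$ gives the tail bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.unique}]
The first claim follows from the strict convexity of~$\sigma$, by comparison with~$\frac12(h_1+h_2)$. If~$\mathsf Dh_1$ has no singular part, then~$u=h_2-h_1$ is a continuum hive which vanishes on~$\partial T$. Since~$\partial_{a_1}^2u=-\mathsf D_2u-\mathsf D_3u\leq0$, we have~$u\geq0$. Integrating~$\mathsf D_2u\geq0$ over a parallelogram gives
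\begin{equation*}
u(x)+u(0)\leq u(x_2,x_2)+u(x_1-x_2,0)=0\,,
\end{equation*}
so that~$u\leq0$.
\end{proof}

\section{Ellipticity in a box}
\label{s.box}

The Dirichlet condition on~$\{\eta_\rho=0\}$ is useful at those configurations from which this facet can be reached by a local move. The obstacles to such a move are the nearly flat rhombi. We show in Section~\ref{ss.flat} that they form small clusters, and we construct the move in Section~\ref{ss.local}.

\subsection{Nearly flat rhombi}
\label{ss.flat}

Let~$\mu_x$ be the minimum of~$\eta_\rho$ over the six rhombi which have~$x$ as an obtuse vertex, and let
\begin{equation*}
W_r\coloneqq\{x\in\T:\mu_x<r\}\,.
\end{equation*}
Connectedness of a set of vertices always refers to the graph which joins points at~$\ell^\infty$ distance at most two. The connected components are called \emph{clusters}. We will use two simple facts: the sets~$\cC+Q_1$ are disjoint for distinct clusters~$\cC$ of a given set, and a rhombus based at~$x$ has its vertices in~$x+Q_1$. Let~$\cC_r(x)$ be the cluster of~$W_r$ containing~$x$, or the empty set if~$x\notin W_r$.

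\begin{proposition}
\label{p.Peierls}
For every~$\rho\in\cR$, $x\in\T$, $r>0$ and integer~$m\geq1$,
\begin{equation}
\label{e.Peierls}
\P[\eta_\rho\geq r]\leq Ce^{-cr}\qquad\text{and}\qquad\P\bigl[|\cC_r(x)|\geq m\bigr]\leq(Cr^{1/90})^m\,.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: One rhombus.}
The variable~$\eta_\rho$ is log-concave and nonnegative, and its mean lies in~$[c,C]$. The first bound follows from~\eqref{e.Borell}, while~\eqref{e.density} gives~$\P[\eta_\rho\leq r]\leq Cr$.

The vector~$\Hs\indc_x$ equals~$1$ on the six rhombi with obtuse vertex~$x$, equals~$-1$ on the six with acute vertex~$x$, and vanishes elsewhere. Let~$\mathcal F_x$ be the~$\sigma$-field generated by~$\eta$ modulo~$\R\,\Hs\indc_x$. Given~$\mathcal F_x$, the vector~$\eta$ is uniform on a segment parallel to~$\Hs\indc_x$, and~$\mu_x$ is uniform on an interval~$[0,Z_x]$. Hence
\begin{equation*}
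\E\bigl[\min\{Z_x^{-1},r^{-1}\}\bigr]=r^{-1}\P[\mu_x\leq r]\leq C\,.
\end{equation*}
Sending~$r\to0$ and using Jensen's inequality, we find that~$\E[\log Z_x]\geq-C$.

\smallskip
\emph{Step 2: Disjoint rhombi.}
Let~$\rho_1,\dots,\rho_N$ be rhombi with pairwise disjoint vertex sets, based at~$x_1,\dots,x_N$. If~$l'\neq l$, then~$\eta_{\rho_{l'}}$ is~$\mathcal F_{x_l}$-measurable. The chain rule for differential entropy gives
\begin{equation*}
\Ent(\eta_{\rho_1},\dots,\eta_{\rho_N})\geq\sum_{l=1}^N\Ent(\eta_{\rho_l}\mid\mathcal F_{x_l})=\sum_{l=1}^N\E[\log Z_{x_l}]\geq-CN\,.
\end{equation*}
By~\eqref{e.entropy} the joint density of these variables is at most~$C^N$. The probability that they are all less than~$r$ is therefore at most~$(Cr)^N$.

\smallskip
\emph{Step 3: Clusters.}
We may assume that~$r$ is small. If~$|\cC_r(x)|\geq m$, then~$W_r$ contains a connected set of~$m$ points including~$x$, and each of these points is an obtuse vertex of a rhombus with~$\eta_\rho<r$. There are at most~$C^m$ choices for the set and the rhombi. At least~$m/2$ of the rhombi are distinct. Each rhombus shares a vertex with at most~$44$ others, so at least~$m/90$ of them are pairwise disjoint. Step~2 and a union bound finish the proof.
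\end{proof}

We now fix~$\gamma\in(0,\frac12]$, depending only on~$S$, such that
\begin{equation}
\label{e.gamma}
\P\bigl[|\cC_{2\gamma}(x)|\geq m\bigr]\leq e^{-m}\qquad\text{for all }m\geq1\,.
\end{equation}

\subsection{Local energy estimates}
\label{ss.local}

Fix a rhombus~$\rho=(0,i)$ and an integer~$L\geq L_0$, where~$L_0=L_0(S)$ is large. Set~$R=L^4$ and assume that~$n\geq10R$. We write~$\Lambda_L$ for a quantity of the form~$\exp(CL^{10})$, where~$C$ may change from line to line. Define
\begin{equation*}
M\coloneqq\min\Bigl\{\max_{x\in X}\mu_x: X\subset Q_{2R}\text{ connected},\ |X|=L\Bigr\}\qquad\text{and}\qquad\cG\coloneqq\{\eta_\rho\leq2L,\ M\geq\gamma\}\,.
\end{equation*}
Note that~$M\geq r$ if and only if every cluster of~$W_r\cap Q_{2R}$ has fewer than~$L$ points.

\begin{lemma}
\label{l.move}
For every~$\eta\in\cG$ there exists~$b\in V$, which depends on~$\eta$ only through the set~$W_\gamma\cap Q_{2R}$, such that
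\begin{equation*}
b_\rho=-1\,,\qquad \max_{\rho'}|b_{\rho'}|\leq C\,,\qquad \eta+\eta_\rho b\in K_s\,,
\end{equation*}
and~$b$ is supported on rhombi based in~$Q_{2R}$.
\end{lemma}

\begin{proof}
\emph{Step 1: A function which violates exactly one constraint.}
We refer to a rhombus~$(x,i)$ by its short diagonal~$[x-a_i,x]$. The vector~$\Hs\min\{\ell_j,0\}$ is the indicator of the rhombi on the line~$\R a_j$. The function~$\min\{0,x_1,x_2\}$ is affine on each lattice triangle, and its image under~$\Hs$ is the indicator of the rhombi on the three rays~$\R_+a_1$, $\R_+a_2$ and~$\R_+a_3$. Set
\begin{equation*}
\zeta_0(x)\coloneqq-\indc_{\{x=0\}}+\min\{0,x_1,x_2\}+\min\{\ell_j(x),0\}+\min\{\ell_k(x),0\}\,.
\end{equation*}
The first term contributes~$-1$ to~$\Hs\zeta_0$ on the six rhombi~$[0,\pm a_l]$, and a nonnegative amount elsewhere. The other terms contribute at least~$1$ on five of these six, and nothing on~$\rho=[-a_i,0]$. Thus~$\zeta_0$ is a Lipschitz function on~$\Z^2$ with
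\begin{equation}
\label{e.zeta0}
(\Hs\zeta_0)_\rho=-1\qquad\text{and}\qquad0\leq(\Hs\zeta_0)_{\rho'}\leq C\quad\text{for }\rho'\neq\rho\,.
\end{equation}

\smallskip
\emph{Step 2: Cutoff.}
Choose~$\chi:\Z^2\to[0,1]$ equal to one on~$Q_{R/2}$ and to zero outside~$Q_R$, with first and second differences bounded by~$CR^{-1}$ and~$CR^{-2}$. Let~$U=Q_{R+1}\setminus Q_{R/2-1}$. The discrete product rule gives, for every rhombus~$\rho'$ based at~$x$,
\begin{equation}
\label{e.cutoff}
\bigl|(\Hs(\chi\zeta_0))_{\rho'}-\chi(x)(\Hs\zeta_0)_{\rho'}\bigr|\leq C_1R^{-1}\indc_U(x)\,.
\end{equation}

\smallskip
\emph{Step 3: Correction on the clusters.}
Let~$W=W_\gamma\cap Q_{2R}$. In each cluster~$\cC$ of~$W$ pick a point~$x_\cC$, and define
\begin{equation*}
z\coloneqq\sum_{\cC\cap U\neq\emptyset}q_{(1,1,1)}(\cdot-x_\cC)\,\indc_{\cC+Q_1}\qquad\text{and}\qquad b\coloneqq\Hs\bigl(\chi\zeta_0+C_1R^{-1}z\bigr)\,.
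\end{equation*}
The clusters have diameter less than~$2L$. Hence~$|z|\leq CL^2$, and~$z$ is supported in~$Q_{2R-1}\setminus Q_1$. It follows that~$b$ defines an element of~$V$ with the stated size and support, and that~$b_\rho=-1$.

Let~$\rho'\neq\rho$ be based at~$x\in Q_{2R}$. If~$x\in W$, then~$(\Hs z)_{\rho'}$ equals one when the cluster of~$x$ meets~$U$, and zero otherwise. In both cases~$b_{\rho'}\geq0$, by~\eqref{e.zeta0} and~\eqref{e.cutoff}. If~$x\notin W$, then~$\eta_{\rho'}\geq\gamma$ and~$b_{\rho'}\geq-CL^2R^{-1}$. In that case
\begin{equation*}
\eta_{\rho'}+\eta_\rho b_{\rho'}\geq\gamma-CL^3R^{-1}=\gamma-CL^{-1}\geq0\,.
\end{equation*}
Therefore~$\eta+\eta_\rho b\in K_s$.
\end{proof}

We need the resulting energy estimate for a family of tilted measures. For~$t\in[0,1]$ and~$\theta\in\R^\cR$, let~$\nu_{t,\theta}$ be the probability measure on~$K_s$ with density proportional to~$\exp(\theta\cdot\eta-\frac t2|\eta|^2)$. Define
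\begin{equation*}
\Theta(\eta)\coloneqq\max\bigl\{|\theta_{\rho'}-t\eta_{\rho'}|:\rho'\text{ based in }Q_{3R}\bigr\}\qquad\text{and}\qquad\cN\coloneqq\{\Theta\leq2\}\,.
\end{equation*}

\begin{proposition}
\label{p.local}
Let~$\nu=\nu_{t,\theta}$. For every~$u\in H^1_\rho(K_s)$,
\begin{equation}
\label{e.local1}
\E_\nu\bigl[u^2\indc_{\cG\cap\cN}\bigr]\leq\Lambda_L\,\E_\nu|Du|^2\,.
\end{equation}
If~$y\in Q_{2R}$ is an obtuse vertex of~$\rho'$, then for every~$u\in H^1_{\rho'}(K_s)$,
\begin{equation}
\label{e.local2}
\E_\nu\bigl[u^2\indc_{\{\eta_{\rho'}=\mu_y\leq1\}\cap\cN}\bigr]\leq\Lambda_L\,\E_\nu|Du|^2\,.
\end{equation}
\end{proposition}

\begin{proof}
Partition~$\cG\cap\cN$ into at most~$2^{CR^2}$ sets according to the value of~$W_\gamma\cap Q_{2R}$. On each such set~$\mathcal A$, the vector~$b$ of Lemma~\ref{l.move} is constant. For~$\eta\in\mathcal A$, the segment~$\{\eta+\tau b:0\leq\tau\leq\eta_\rho\}$ lies in~$K_s$ and ends on~$\{\eta_\rho=0\}$. Hence, for almost every~$\eta\in\mathcal A$,
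\begin{equation}
\label{e.line}
u(\eta)^2\leq2L|b|^2\int_0^{\eta_\rho}|Du(\eta+\tau b)|^2\,d\tau\,.
\end{equation}
From~$\eta$ to~$\eta+\tau b$, the logarithm of the density of~$\nu$ changes by
\begin{equation*}
\tau\,b\cdot(\theta-t\eta)-\tfrac12t\tau^2|b|^2\geq-CL^2R^2=-CL^{10}\,.
\end{equation*}
Integrate~\eqref{e.line} over~$\mathcal A$ and, for each fixed~$\tau\leq2L$, change variables from~$\eta$ to~$\eta+\tau b$. This yields~$\E_\nu[u^2\indc_{\mathcal A}]\leq\Lambda_L\E_\nu|Du|^2$. Summing over~$\mathcal A$ gives~\eqref{e.local1}.

The proof of~\eqref{e.local2} is the same, with the single direction~$b=-\Hs\indc_y$. Indeed~$b_{\rho'}=-1$, and~$\eta+\eta_{\rho'}b\in K_s$ whenever~$\eta_{\rho'}=\mu_y$.
\end{proof}

We next approximate~$\eta_\rho$ by a function whose gradient involves only the directions controlled by Proposition~\ref{p.local}:
\begin{equation}
\label{e.G}
G\coloneqq\max\Bigl\{0,\ \min\bigl\{\eta_\rho,\ 2L-\eta_\rho,\ L(M/\gamma-1)\bigr\}\Bigr\}\,.
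\end{equation}
We have~$0\leq G\leq\min\{\eta_\rho,L\}\indc_\cG$, and~$G=\eta_\rho$ when~$\eta_\rho\leq L$ and~$M\geq2\gamma$. By~\eqref{e.Peierls}, \eqref{e.gamma} and the Cauchy--Schwarz inequality,
\begin{equation}
\label{e.G.approx}
\E\bigl[(\eta_\rho-G)^2\bigr]\leq C\bigl(e^{-cL}+R^2e^{-L}\bigr)^{1/2}\leq Ce^{-cL}\,.
\end{equation}
Given~$(t,\theta)$, let~$\Xi=\max\{0,\min\{1,2-\Theta\}\}$. We denote by~$G_x$ and~$\Xi_x$ the same functions with the origin moved to~$x\in\T$.

\begin{proposition}
\label{p.operator}
For every~$\nu=\nu_{t,\theta}$ and every smooth function~$F$,
\begin{equation*}
\sum_{x\in\T}\Cov_\nu[G_x\Xi_x,F]^2\leq\Lambda_L\Var_\nu[F]\,.
\end{equation*}
\end{proposition}

\begin{proof}
Let~$\beta$ be the vector field associated to~$F$ by Proposition~\ref{p.duality}. Since~$\beta$ takes values in~$V$ and has zero normal trace, we have~$\beta_{\rho'}\in H^1_{\rho'}(K_s)$ for every~$\rho'$.

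The function~$G$ is piecewise affine. At almost every point where~$DG\neq0$, one of two cases occurs. In the first, $\eta\in\cG$ and~$\beta\cdot DG=\pm\beta_\rho$. In the second, the minimum in~\eqref{e.G} is attained by the last entry, which forces~$M\leq2\gamma\leq1$. Then~$\beta\cdot DG=L\gamma^{-1}\beta_{\rho'}$, where~$\rho'$ has an obtuse vertex~$y\in Q_{2R}$ and~$\eta_{\rho'}=\mu_y=M$.

We also have~$\Xi\leq\indc_\cN$ and~$|\beta\cdot D\Xi|\leq t\max|\beta_{\rho'}|$, where the maximum is over the rhombi based in~$Q_{3R}$. Proposition~\ref{p.local} therefore gives
\begin{equation*}
\Cov_\nu[G\Xi,F]^2\leq\E_\nu\bigl[(\beta\cdot D(G\Xi))^2\bigr]\leq\Lambda_L\sum_{\rho'\text{ based in }Q_{3R}}\E_\nu\bigl[|D\beta_{\rho'}|^2+t\beta_{\rho'}^2\bigr]\,.
\end{equation*}
The same bound holds around each~$x\in\T$. We sum over~$x$ and apply~\eqref{e.duality}.
\end{proof}

\section{Summation over scales}
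\label{s.scales}

To pass from~\eqref{e.local1} to~\eqref{e.cg.intro} we must show that a function of small energy cannot be concentrated on the complement of~$\cG$. This amounts to an~$H^{-1}$ bound on~$G-\E[G]$. Section~\ref{ss.SL} introduces the scales and estimates the contribution of each. Section~\ref{ss.cg} sums these contributions.

\subsection{Stochastic localization}
\label{ss.SL}

We use the description of stochastic localization as a filtering problem; see~\cite{Eld13,EM22,KL22}. Let~$B$ be a standard Brownian motion in~$\R^\cR$, independent of~$\eta$, and let~$\theta_t=t\eta+B_t$. The conditional law of~$\eta$ given~$(\theta_\tau)_{\tau\leq t}$ is~$\nu_{t,\theta_t}$. We write~$\E_t$, $\Var_t$ and~$\Cov_t$ for the corresponding conditional quantities. For bounded~$u$, the martingale~$\E_t[u]$ has differential~$\Cov_t[u,\eta]\cdot d\widetilde B_t$, where~$\widetilde B$ is the innovation Brownian motion. Consequently, for bounded~$u$ and~$v$,
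\begin{equation}
\label{e.SL}
\Cov\bigl[\E_t[u],\E_t[v]\bigr]=\int_0^t\E\bigl[\Cov_\tau[u,\eta]\cdot\Cov_\tau[v,\eta]\bigr]\,d\tau\,.
\end{equation}
Let~$A_t$ be the conditional covariance matrix of~$\eta$. By~\eqref{e.BL},
\begin{equation}
\label{e.BLt}
\Var_t[u]\leq t^{-1}\E_t|Du|^2\qquad\text{and}\qquad A_t\leq t^{-1}\mathrm{Id}\,.
\end{equation}

\begin{lemma}
\label{l.trace}
Let~$G$ be as in~\eqref{e.G} and let~$v_t\coloneqq\Cov_t[G,\eta]\in\R^\cR$. For~$t\in(0,1]$ and~$m\in\{0,1\}$,
\begin{equation*}
\E\bigl[v_t\cdot A_t^mv_t\bigr]\leq\Lambda_L\bigl(1+n^{-2}\,\E[\tr A_t^{m+1}]\bigr)\,.
\end{equation*}
\end{lemma}

\begin{proof}
Define~$\Xi_x$ using~$\theta=\theta_t$, and let~$v^x=\Cov_t[G_x\Xi_x,\eta]$. Let~$(f_l)$ be an orthonormal basis of eigenvectors of~$A_t$, with eigenvalues~$\lambda_l$. Proposition~\ref{p.operator} gives
\begin{equation*}
\sum_{x}v^x\cdot A_t^mv^x=\sum_l\lambda_l^m\sum_x\Cov_t[G_x\Xi_x,f_l\cdot\eta]^2\leq\Lambda_L\tr A_t^{m+1}\,.
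\end{equation*}
The law of~$(\eta,\theta_t)$ is translation invariant, so the~$n^2$ terms on the left have the same expectation.

It remains to consider~$v'=v_t-v^0=\Cov_t[G(1-\Xi),\eta]$. By~\eqref{e.BLt} and the Cauchy--Schwarz inequality,
\begin{equation*}
v'\cdot A_t^mv'\leq t^{-m-1}\,\E_t\bigl[G^2(1-\Xi)^2\bigr]\,.
\end{equation*}
Since~$\theta_t-t\eta=B_t$, the expectation of the right side is at most~$CL^2R^2t^{-2}e^{-1/(2t)}\leq\Lambda_L$.
\end{proof}

The quantity which we sum over scales is
\begin{equation}
\label{e.w}
w(t)\coloneqq\sum_{i=1}^3\Var\bigl[\E_t[\eta_{(0,i)}]\bigr]=n^{-2}\int_0^t\E[\tr A_\tau^2]\,d\tau\,.
\end{equation}
The equality follows from~\eqref{e.SL} and translation invariance.

\begin{proposition}
\label{p.decay}
For every~$t\in(0,1]$ we have~$w(t)\leq C\exp(-c|\log t|^{1/10})$.
\end{proposition}

\begin{proof}
We claim that, for every integer~$L\geq L_0$,
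\begin{equation}
\label{e.wL}
w(t)\leq Ce^{-cL}+\Lambda_Lt\,.
\end{equation}
Suppose first that~$n\geq10L^4$. Since~$\E[\tr A_t]\leq\sum_\rho\Var[\eta_\rho]\leq Cn^2$, Lemma~\ref{l.trace} with~$m=0$ and~\eqref{e.SL} give~$\Var[\E_t[G]]\leq\Lambda_Lt$. Combining this with~\eqref{e.G.approx} proves~\eqref{e.wL}. If instead~$n<10L^4$, then~$|\eta|\leq Cn^2$ and~\eqref{e.w} give~$w(t)\leq Cn^6t\leq\Lambda_Lt$.

Now take~$L=\lfloor c_1|\log t|^{1/10}\rfloor$, with~$c_1$ so small that~$\Lambda_L\leq t^{-1/2}$. If this integer is less than~$L_0$, we use the bound~$w\leq C$.
\end{proof}

\subsection{The coarse-graining inequality}
\label{ss.cg}

\begin{proposition}
\label{p.cg}
For every~$\rho\in\cR$ and~$u\in H^1_\rho(K_s)$,
\begin{equation*}
\E|u|\leq C\bigl(\E|Du|^2\bigr)^{1/2}\,.
\end{equation*}
\end{proposition}

\begin{proof}
We may assume that~$\rho=(0,i)$. By~\eqref{e.G.approx} we can fix~$L$, depending only on~$S$, such that~$\E[G]\geq s_i/2$. From now on~$\Lambda_L\leq C$.

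\smallskip
\emph{Step 1: The negative norm.}
We show that, for every~$u\in H^1(K_s)$,
\begin{equation}
\label{e.Hminus}
|\Cov[G,u]|\leq C\bigl(\E|Du|^2\bigr)^{1/2}\,.
\end{equation}
By density we may take~$u$ smooth. By~\eqref{e.SL},
\begin{equation*}
\Cov[G,u]=\E\bigl[\Cov_1[G,u]\bigr]+\int_0^1\E\bigl[\Cov_t[u,v_t\cdot\eta]\bigr]\,dt\,.
\end{equation*}
The first term is bounded by~$L(\E|Du|^2)^{1/2}$, by~\eqref{e.BLt}. For the second we use~\eqref{e.BLt}, Lemma~\ref{l.trace} with~$m=1$, and~\eqref{e.w}:
\begin{equation*}
\E\bigl|\Cov_t[u,v_t\cdot\eta]\bigr|\leq\E\bigl[\Var_t[u]\bigr]^{1/2}\,\E[v_t\cdot A_tv_t]^{1/2}\leq C\bigl(\E|Du|^2\bigr)^{1/2}\Bigl(\frac{1+w'(t)}t\Bigr)^{1/2}\,.
\end{equation*}
Split~$(0,1]$ into the intervals~$(3^{-m-1},3^{-m}]$. The Cauchy--Schwarz inequality on each of them and Proposition~\ref{p.decay} yield
\begin{equation*}
\int_0^1\Bigl(\frac{w'(t)}t\Bigr)^{1/2}dt\leq C\sum_{m=0}^\infty w(3^{-m})^{1/2}\leq C\sum_{m=0}^\infty\exp(-cm^{1/10})\leq C\,.
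\end{equation*}
This proves~\eqref{e.Hminus}.

\smallskip
\emph{Step 2: Conclusion.}
Let~$u\in H^1_\rho(K_s)$. Since~$0\leq G\leq L\indc_\cG$,
\begin{equation*}
\E[G]\,\E|u|=\E[G|u|]-\Cov[G,|u|]\leq L\,\E[u^2\indc_\cG]^{1/2}+\bigl|\Cov[G,|u|]\bigr|\,.
\end{equation*}
We bound the first term by~\eqref{e.local1} with~$t=0$ and~$\theta=0$, and the second by~\eqref{e.Hminus}.
\end{proof}

\section{Fluctuations and the surface tension}
\label{s.proofs}

Proposition~\ref{p.cg} is our lower ellipticity bound. The matching upper bound says that a constant vector field can be made tangent to the facets at a bounded cost in energy.

\begin{proposition}
\label{p.test}
There exists~$\eps=\eps(S)>0$ with the following property. For every~$f\in V\oplus\R^3\subset\R^\cR$ there exists a Lipschitz map~$\beta:\R^\cR\to V+\R f$ such that~$\beta_\rho=0$ on~$\{\eta_\rho<\eps\}$ for each~$\rho$ and, for every~$s\in S$,
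\begin{equation}
\label{e.test}
\E|\beta-f|^2\leq\tfrac14|f|^2\qquad\text{and}\qquad\sum_{\rho}\E|\partial_\rho\beta|^2\leq C|f|^2\,.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: A fixed set of vertices.}
Let~$f_m(x)$ be the~$\ell^2$ norm of~$f$ over the rhombi based in~$x+Q_{10m}$. For~$m\geq1$,
\begin{equation}
\label{e.fm}
\sum_xf_m(x)^2\leq Cm^2|f|^2\,.
\end{equation}
The periodic extension of~$f$ equals~$\Hs h$, where~$h:\Z^2\to\R$ is the sum of a periodic function and a quadratic polynomial. Since~$a_1+a_2+a_3=0$, each second difference of~$h$ in the coordinate directions is a signed sum of at most two nearby entries of~$f$.

Call~$W\subset\T$ \emph{admissible} if each of its clusters has at most~$n/10$ points. Such a cluster~$\cC$ lies in a box which lifts to~$\Z^2$. Subtract from~$h$ the affine function which agrees with it on a lattice triangle touching~$\cC$, and multiply by~$\indc_{\cC+Q_1}$. This gives a function~$z_\cC$ on~$\T$, chosen to depend only on~$\cC$ and~$f$, such that~$\Hs z_\cC=f$ on the rhombi based in~$\cC$. Moreover, if~$\cC$ and~$x$ lie in a common connected set of~$m$ points, then
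\begin{equation}
\label{e.zC}
\max|z_\cC|\leq Cm^2f_m(x)\,.
\end{equation}
Put~$\beta^W=f-\sum_\cC\Hs z_\cC$ if~$W$ is admissible, and~$\beta^W=0$ otherwise. In both cases~$\beta^W$ vanishes on the rhombi based in~$W$, and~$|\beta^W|\leq Cn^3|f|$.

\smallskip
\emph{Step 2: Averaging over the threshold.}
For~$\eps\leq\gamma$ to be chosen, define
\begin{equation*}
\beta(\eta)\coloneqq\frac1\eps\int_\eps^{2\eps}\beta^{W_r(\eta)}\,dr\,.
\end{equation*}
This map is Lipschitz, and~$\beta_\rho=0$ when~$\eta_\rho<\eps$. Almost surely the entries of~$\eta$ are distinct and differ from~$\eps$ and~$2\eps$. At such a point~$\beta$ is differentiable, and
\begin{equation*}
\partial_\rho\beta=\eps^{-1}\indc_{\{\eps<\eta_\rho<2\eps\}}\bigl(\beta^W-\beta^{W'}\bigr)\,,
\end{equation*}
where~$W=W_{\eta_\rho}$ and~$W'$ is the union of~$W$ and the two obtuse vertices of~$\rho$.

Suppose that~$W_{2\eps}$ is admissible, and let~$N_x=|\cC_{2\eps}(x)|$. If~$\rho$ is based at~$x$ and~$\eta_\rho<2\eps$, then~$W$ and~$W'$ have the same clusters outside~$\cC_{2\eps}(x)$. Hence~\eqref{e.zC} gives
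\begin{equation*}
|\beta-f|^2+\eps^2\sum_\rho|\partial_\rho\beta|^2\leq C\sum_xN_x^5f_{N_x}(x)^2\,.
\end{equation*}
By~\eqref{e.gamma}, the set~$W_{2\eps}$ fails to be admissible with probability at most~$n^2e^{-n/10}$. In that case the left side is at most~$Cn^8|f|^2$. Using~\eqref{e.Peierls} and~\eqref{e.fm}, we obtain
\begin{equation*}
\E|\beta-f|^2+\eps^2\sum_\rho\E|\partial_\rho\beta|^2\leq C\Bigl(\sum_{m\geq1}m^7(C\eps^{1/90})^m+n^{10}e^{-n/10}\Bigr)|f|^2\,.
\end{equation*}
This is at most~$\frac14|f|^2$ when~$\eps$ is small and~$n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.var}]
By mollification it suffices to prove~\eqref{e.var.Lip} for smooth~$F$. Let~$\beta$ be given by Proposition~\ref{p.duality}, so that~$\beta_\rho\in H^1_\rho(K_s)$ for every~$\rho$. By Proposition~\ref{p.cg},
\begin{equation}
\label{e.var.proof}
\Var[F]=\sum_\rho\E[\beta_\rho\,\partial_\rho F]\leq C\sum_\rho\|\partial_\rho F\|_{L^\infty}\bigl(\E|D\beta_\rho|^2\bigr)^{1/2}\leq C\Bigl(\sum_\rho\|\partial_\rho F\|_{L^\infty}^2\Bigr)^{1/2}\Var[F]^{1/2}\,.
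\end{equation}
This proves~\eqref{e.var.Lip} and the upper bound in~\eqref{e.var.two}.

For the lower bound, let~$f\in V$ and take~$\beta$ from Proposition~\ref{p.test}. Then~$\E[\beta\cdot f]\geq\frac12|f|^2$ by~\eqref{e.test}, and Proposition~\ref{p.CR} gives~$\frac14|f|^4\leq C|f|^2\Var[f\cdot\eta]$.
\end{proof}

To treat the surface tension we apply the same two estimates in an ensemble where the mean Hessian is random.

\begin{proof}[Proof of Theorem~\ref{t.sigma}]
Fix a unit vector~$\xi\in\R^3$ and a nondegenerate compact interval~$I$ such that~$s+r\xi\in S$ for all~$r\in I$. Let~$\varphi(r)=\sigma(s+r\xi)$. It is enough to show that~$c\leq\varphi''\leq C$ in the sense of distributions on the interior of~$I$.

\smallskip
\emph{Step 1: The enlarged polytope.}
As an element of~$\R^\cR$, the vector~$\xi$ has norm~$n$ and is orthogonal to~$V$. Consider the polytope~$\widehat K=\bigcup_{r\in I}K_{s+r\xi}$ in~$s+(V\oplus\R\xi)$. On~$\widehat K$ the parameter~$r$ is an affine function with~$|Dr|=1/n$, and~$F\coloneqq\xi\cdot\eta$ differs from~$n^2r$ by a constant. For~$p\in\R$, let~$\pi_p$ be the probability measure on~$\widehat K$ with density proportional to~$\exp(n^2pr)$. Conditionally on~$r$, it is uniform on~$K_{s+r\xi}$. Define
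\begin{equation*}
\psi_n(p)\coloneqq n^{-2}\log\int_I\exp\bigl(n^2(pr-\sigma_n(s+r\xi))\bigr)\,dr\,.
\end{equation*}
By differentiation, and by the uniform convergence in~\eqref{e.sigma},
\begin{equation*}
\psi_n''(p)=n^{-2}\Var_{\pi_p}[F]\qquad\text{and}\qquad\lim_{n\to\infty}\psi_n(p)=\psi(p)\coloneqq\max_{r\in I}\bigl(pr-\varphi(r)\bigr)\,.
\end{equation*}

\smallskip
\emph{Step 2: Uniform convexity.}
Apply Proposition~\ref{p.duality} to~$\pi_p$ and~$F$. The resulting field satisfies~$\beta_\rho\in H^1_\rho(\widehat K)$. For almost every~$r$, the restriction of~$\beta_\rho$ to the slice~$K_{s+r\xi}$ belongs to~$H^1_\rho(K_{s+r\xi})$. Indeed, if smooth functions converge to~$\beta_\rho$ in~$H^1(\widehat K)$, then along a subsequence both they and their traces converge on almost every slice.

Applying Proposition~\ref{p.cg} on each slice and averaging, we get~$\E_{\pi_p}|\beta_\rho|\leq C(\E_{\pi_p}|D\beta_\rho|^2)^{1/2}$. The computation~\eqref{e.var.proof} then gives~$\Var_{\pi_p}[F]\leq Cn^2$, that is, $\psi_n''\leq C$ on~$\R$. Therefore~$\psi$ is differentiable, $\psi'$ is~$C$-Lipschitz, and~$\psi_n'\to\psi'$. Since~$\varphi$ is the Legendre transform of~$\psi$ on~$I$, we conclude that~$\varphi''\geq1/C$.

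\smallskip
\emph{Step 3: Regularity.}
The unique maximizer in the definition of~$\psi(p)$ is~$\psi'(p)$. Hence~$r\to\psi'(p)$ in~$\pi_p$-probability as~$n\to\infty$. Suppose that~$\psi'(p)$ lies in the interior of~$I$. Choose a smooth function~$\chi:\R\to[0,1]$, compactly supported in this interior, which equals one near~$\psi'(p)$. Let~$\beta$ be given by Proposition~\ref{p.test} with~$f=\xi$. Using~\eqref{e.test} on each slice, we find
\begin{equation*}
\E_{\pi_p}[\chi(r)\beta\cdot DF]\geq\tfrac12n^2\,\E_{\pi_p}[\chi(r)]\qquad\text{and}\qquad\E_{\pi_p}\|D(\chi(r)\beta)\|^2\leq Cn^2+C\|\chi'\|_{L^\infty}^2\,.
\end{equation*}
Proposition~\ref{p.CR} applies to the field~$\chi(r)\beta$ on~$\widehat K$, and shows that~$\liminf_n\psi_n''(p)\geq c$.

By Fatou's lemma, $|\psi'(p_2)-\psi'(p_1)|\geq c|p_2-p_1|$ whenever~$\psi'(p_1)$ and~$\psi'(p_2)$ are interior points of~$I$. Equivalently, if~$p_1$ and~$p_2$ are subgradients of~$\varphi$ at interior points~$r_1$ and~$r_2$, then~$|p_2-p_1|\leq C|r_2-r_1|$. This is the bound~$\varphi''\leq C$.
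\end{proof}

\appendix

\section{Inequalities for log-concave measures}
\label{s.app}

Linear images of log-concave random vectors are log-concave. We use three further standard facts, in which the constants are universal. For the first two see~\cite[Chapter~2]{BGVV14}, and for the third see~\cite{BM11}. If~$X$ is log-concave and~$\|\cdot\|$ is a seminorm, then Borell's lemma gives
\begin{equation}
\label{e.Borell}
\P\bigl[\|X\|>\lambda\,\E\|X\|\bigr]\leq Ce^{-c\lambda}\,.
\end{equation}
A log-concave density~$p$ on~$\R$ with mean~$\bar r$ and variance~$\varsigma^2$ satisfies
\begin{equation}
\label{e.density}
p(r)\leq C\varsigma^{-1}e^{-c|r-\bar r|/\varsigma}\leq C|r-\bar r|^{-1}\,.
\end{equation}
If~$X$ has a log-concave density~$p$ on~$\R^N$, with differential entropy~$\Ent(X)=-\int p\log p$, then
\begin{equation}
\label{e.entropy}
\|p\|_{L^\infty}\leq\exp\bigl(N-\Ent(X)\bigr)\,.
\end{equation}

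In the rest of the appendix, $K$ is a bounded convex polytope with nonempty interior in a Euclidean affine space. We let~$\nu$ be the probability measure on~$K$ with density proportional to~$e^{-\Phi}$, where~$\Phi$ is smooth on the whole space, and we write~$\delta\beta=\beta\cdot D\Phi-\operatorname{div}\beta$. The first proposition is the usual Bochner argument on a convex body; compare~\cite{Kla09}.

\begin{proposition}
\label{p.duality}
Suppose that~$D^2\Phi\geq t\,\mathrm{Id}$ with~$t\geq0$. For every smooth~$F$ there exists a vector field~$\beta\in H^1(K)$ with zero normal trace such that, for every Lipschitz function~$u$,
\begin{equation}
\label{e.duality}
\Cov_\nu[F,u]=\E_\nu[\beta\cdot Du]\qquad\text{and}\qquad\E_\nu\bigl[\|D\beta\|^2+t|\beta|^2\bigr]\leq\Var_\nu[F]\,.
\end{equation}
In particular, if~$t>0$, we have the Brascamp--Lieb inequality
\begin{equation}
\label{e.BL}
\Var_\nu[F]\leq t^{-1}\E_\nu|DF|^2\,.
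\end{equation}
\end{proposition}

\begin{proof}
Take smooth convex bodies~$K^m$ decreasing to~$K$, with corresponding measures~$\nu_m$. Solve~$\delta(DU_m)=F-\E_{\nu_m}[F]$ in~$K^m$ with Neumann boundary conditions. Then~$\beta_m=DU_m$ satisfies~\eqref{e.duality} for~$\nu_m$. The identity is an integration by parts. The inequality is the weighted Reilly formula~\cite[Theorem~1.1]{KM17}, in which the boundary term is nonnegative by convexity.

The Poincar\'e constants of the measures~$\nu_m$ are bounded in~$m$, and hence so are the norms~$\|\beta_m\|_{H^1(K^m)}$. Let~$\beta$ be a weak limit point in~$H^1(K)$. Since~$|K^m\setminus K|\to0$, both statements in~\eqref{e.duality} pass to the limit. Testing with~$u$ supported in the interior gives~$\delta\beta=F-\E_\nu[F]$. Testing with general~$u$ then shows that the normal trace vanishes. Taking~$u=F$ gives~\eqref{e.BL}.
\end{proof}

\begin{proposition}
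\label{p.CR}
Suppose that~$\Phi$ is affine. Let~$\beta$ be a Lipschitz vector field on the whole space such that, for each facet of~$K$, the component of~$\beta$ normal to that facet vanishes in a neighbourhood of it. Then for every smooth~$F$,
\begin{equation*}
\E_\nu[\beta\cdot DF]^2\leq\Var_\nu[F]\,\E_\nu\|D\beta\|^2\,.
\end{equation*}
\end{proposition}

\begin{proof}
By mollification we may assume that~$\beta$ is smooth. Both~$\beta$ and~$(D\beta)\beta$ are tangent to the facets, so integration by parts against them produces no boundary terms. Since~$D^2\Phi=0$, we have the pointwise identity
\begin{equation*}
\beta\cdot D(\delta\beta)=\delta\bigl((D\beta)\beta\bigr)+\tr\bigl((D\beta)^2\bigr)\,.
\end{equation*}
It follows that
\begin{equation*}
\E_\nu[(\delta\beta)^2]=\E_\nu[\beta\cdot D(\delta\beta)]=\E_\nu\bigl[\tr((D\beta)^2)\bigr]\leq\E_\nu\|D\beta\|^2\,.
\end{equation*}
The claim now follows from~$\E_\nu[\beta\cdot DF]=\Cov_\nu[\delta\beta,F]$ and the Cauchy--Schwarz inequality.
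\end{proof}

\begin{thebibliography}{BGVV14}

\bibitem[AK25]{AK25} S.~Armstrong and T.~Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.} 242 (2025).

\bibitem[BM11]{BM11} S.~Bobkov and M.~Madiman. The entropy per coordinate of a random vector is highly constrained under convexity conditions. \emph{IEEE Trans. Inform. Theory} 57 (2011).

\bibitem[BGVV14]{BGVV14} S.~Brazitikos, A.~Giannopoulos, P.~Valettas and B.-H.~Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. American Mathematical Society, 2014.

\bibitem[Dar23]{Dar23} P.~Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547.

\bibitem[EM22]{EM22} A.~El Alaoui and A.~Montanari. An information-theoretic view of stochastic localization. \emph{IEEE Trans. Inform. Theory} 68 (2022).

\bibitem[Eld13]{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geom. Funct. Anal.} 23 (2013).

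\bibitem[GN24]{GN24} A.~Gangopadhyay and H.~Narayanan. On the randomized Horn problem and the surface tension of hives. Preprint, 2024.

\bibitem[HS94]{HS94} B.~Helffer and J.~Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74 (1994).

\bibitem[Kla09]{Kla09} B.~Klartag. A Berry--Esseen type inequality for convex bodies with an unconditional basis. \emph{Probab. Theory Related Fields} 145 (2009).

\bibitem[KL22]{KL22} B.~Klartag and J.~Lehec. Bourgain's slicing problem and KLS isoperimetry up to polylog. \emph{Geom. Funct. Anal.} 32 (2022).

\bibitem[KT99]{KT99} A.~Knutson and T.~Tao. The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture. \emph{J. Amer. Math. Soc.} 12 (1999).

\bibitem[KT01]{KT01} A.~Knutson and T.~Tao. Honeycombs and sums of Hermitian matrices. \emph{Notices Amer. Math. Soc.} 48 (2001).

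\bibitem[KM17]{KM17} A.~Kolesnikov and E.~Milman. Brascamp--Lieb-type inequalities on weighted Riemannian manifolds with boundary. \emph{J. Geom. Anal.} 27 (2017).

\bibitem[Lau25]{Lau25} A.~Lau. Stochastic homogenization of coarse-grained elliptic equations. arXiv:2512.18469.

\bibitem[MaP22]{MaP22} A.~Magazinov and R.~Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50 (2022).

\bibitem[MiP15]{MiP15} P.~Mi\l o\'s and R.~Peled. Delocalization of two-dimensional random surfaces with hard-core constraints. \emph{Comm. Math. Phys.} 340 (2015).

\bibitem[NaSp97]{NaSp97} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183 (1997).

\bibitem[Nar20]{Nar20} H.~Narayanan. Random discrete concave functions on an equilateral lattice with periodic Hessians. Preprint, 2020.

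\bibitem[Nar25]{Nar25} H.~Narayanan. On the limit of random hives with GUE boundary conditions. Preprint, 2025.

\bibitem[NS24]{NS24} H.~Narayanan and S.~Sheffield. Large deviations for random hives and the spectrum of the sum of two random matrices. \emph{Ann. Probab.} 52 (2024).

\bibitem[NST24]{NST24} H.~Narayanan, S.~Sheffield and T.~Tao. Sums of GUE matrices and concentration of hives from correlation decay of eigengaps. \emph{Probab. Theory Related Fields} 190 (2024).

\bibitem[OAI26]{OAI26} OpenAI. Uniform real Lipschitz surfaces on the triangular lattice. Preprint, github.com/openai/math, 2026.

\bibitem[Ric07]{Ric07} T.~Richthammer. Translation-invariance of two-dimensional Gibbsian point processes. \emph{Comm. Math. Phys.} 274 (2007).

\bibitem[Sel24]{Sel24} M.~Sellke. Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality. arXiv:2402.18737.

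\bibitem[She05]{She05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\end{thebibliography}

\end{document}
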